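\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rII}{\mathrm{II}}
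\allowdisplaybreaks
\begin{document}
\title{Finite-time blow-up for the axisymmetric inhomogeneous Navier--Stokes system with horizontal viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the variable-density system with horizontal viscosity
\[
\left\{\begin{array}{l}
\rho(\partial_t\bu+\bu\cdot\nabla\bu)-\Delta_h\bu+\nabla\Pi=-g(\rho-1)e_n+f,\\
\partial_t\rho+\bu\cdot\nabla\rho=0,\qquad \operatorname{div}\bu=0,
\end{array}\right.
\]
in $\RR^2$, and in $\RR^3$ for axisymmetric flows without swirl. Its Boussinesq approximation is known to have global solutions for large data in both settings. We prove that the system itself can blow up in finite time. The fluid starts from rest, with a smooth density that is uniformly as close to $1$ as we wish and, in dimension three, equals $1$ near the axis. The force $f$ is compactly supported and $C^\infty$ in space and time up to the singular time, and the mass equation has no source. The velocity and its horizontal derivatives stay bounded, but the density is unbounded in every H\"older space. The mechanism is a chain of echoes in thin horizontal layers, in which the viscosity averages the velocity but not the density.
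\end{abstract}

\section{Introduction}

The Boussinesq system describes a fluid whose density variations are kept in the gravity term and neglected in the inertia. In models of the ocean and the atmosphere the vertical viscosity is often dropped as well (see \cite{CDGG}). Without diffusion of the density, this leads to
\begin{equation}\label{HBS}
\partial_t\bu+\bu\cdot\nabla\bu-\Delta_h\bu+\nabla\Pi=\rho e_n,\qquad
\partial_t\rho+\bu\cdot\nabla\rho=0,\qquad\operatorname{div}\bu=0.
\end{equation}
Here $n=2,3$, the last coordinate $z$ is vertical, and $\Delta_h$ is the Laplacian in the other coordinates.

In dimension two, Danchin and Paicu \cite{DP} proved that \eqref{HBS} is globally well-posed for large data; see also \cite{LLT}. In dimension three, axisymmetric flows without swirl were treated with full viscosity in \cite{AHK,HR}, and with horizontal viscosity and diffusion in \cite{MZ1}. Miao and Zheng \cite{MZ2} then obtained global well-posedness for \eqref{HBS} in this class, when the initial density perturbation vanishes near the axis. It is natural to ask whether these theorems describe the fluid, or only its Boussinesq approximation. The system being approximated is
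\begin{equation}\label{INS}\tag{HINS}
\left\{\begin{array}{l}
\rho(\partial_t\bu+\bu\cdot\nabla\bu)-\Delta_h\bu+\nabla\Pi=-g(\rho-1)e_n+f,\\
\partial_t\rho+\bu\cdot\nabla\rho=0,\qquad\operatorname{div}\bu=0,\\
(\rho,\bu)|_{t=0}=(\rho_0,\bu_0),
\end{array}\right.
\end{equation}
where $g\in\RR$ is the gravity constant and $f$ is a given force per unit volume.

If $\Delta_h$ is replaced by $\Delta$, planar flows are globally regular \cite{LS}. So are axisymmetric flows outside a cylinder \cite{GWX}, and swirl-free axisymmetric flows in $\RR^3$ under a smallness condition on the density \cite{AZ}. For \eqref{INS} itself, global planar solutions have been obtained in perturbative regimes \cite{GPY,AGZ}. To our knowledge, the question for large data was open, with or without a force.

In the opposite direction, C\'ordoba and Mart\'inez-Zoroa \cite{CM} developed a method for producing forced singularities from an infinite sequence of layers. It has given blow-up with forces smooth in space and time for the porous media equation \cite{ABC} and for the inviscid Boussinesq system \cite{AB}. For the inhomogeneous Euler equations, see \cite{CLM} (with H\"older forces in both equations) and \cite{IE}. The forced Navier--Stokes singularity of \cite{OAI} (see also \cite{LR}) is a collapsing vortex with swirl and unbounded velocity. None of these results covers a viscous flow that is planar or swirl-free.

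Let us write \eqref{INS} in a form common to both dimensions. For $n=2$, put $x=x_1$, $(u,w)=\bu$ and $m=1$. For $n=3$ and $\bu=u_re_r+u_ze_z$, put $x=r^2/2$, $(u,w)=(ru_r,u_z)$ and $m=2x$. With $D_t=\partial_t+u\partial_x+w\partial_z$ and $p=\Pi$, the system becomes $D_t\rho=0$, $u_x+w_z=0$, and
\begin{equation}\label{E}
\begin{aligned}
E_1&:=\rho a-u_{xx}+p_x=f_h/\sqrt m, &\qquad a&:=\frac{D_tu}{m}-\frac{m'u^2}{2m^2},\\
E_2&:=\mathcal V+p_z=f_z, & \mathcal V&:=\rho D_tw-(mw_x)_x+g(\rho-1).
\end{aligned}
\end{equation}
Here $f_h$ is the horizontal or radial component of $f$. In \eqref{HBS} the density creates vorticity only through a horizontal derivative, which the viscosity can absorb. In \eqref{E} there is also the torque $a\,\partial_z\rho$, produced by the horizontal acceleration $a$.

We now describe how this torque is used. Consider a layer of thickness $d$ around $z=0$, and perturbations with a fast horizontal phase $y$ of frequency $k\ll1/d$. The viscosity makes the horizontal velocity $v$ independent of $y$, but it does not act on the density perturbation $\theta$. Schematically,
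\[
\partial_t\theta+W\partial_z\theta+v\,\partial_y\theta=0,\qquad \partial_tv+a\av\theta=0,
\]
where $\av\cdot$ is the mean in $y$ and $W(t,y)$ is the vertical velocity of the layer. A pulse of $W$ that moves the layer by its own thickness will be called a \emph{kick}. If $d$ is below a high power of $1/k$, a kick needs only a force that is small in a strong norm.

A first kick turns the vertical density gradient into a horizontal ripple $G\sin y$. We then insert a much thinner and weaker layer. In a time $\eps$ it pushes the ripple sideways, and so creates a perturbation of order $G\eps^2\av\theta\cos y$, which has zero mean. A kick at the scale of the thin layer converts a fixed fraction of this perturbation back into a mean. Each such cycle multiplies the amplitude by about $G\eps^2\gg1$. After finitely many cycles the thin layer is strong enough to carry the next ripple.

Several ideas are borrowed. The layer-by-layer scheme is that of \cite{CM,AB}, and the slow increase of the number of controlled derivatives follows \cite{ABC}. Acceleration is used as an effective gravity in \cite{CLM}. The amplification is a relative of the plasma echo \cite{GOM} and of the Boussinesq echo chains in \cite{Zi}. High-order corrections to a growing wave are in the spirit of \cite{Gr}.

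The main result is the following.

\begin{theorem}\label{main}
Let $n\in\{2,3\}$, $g\in\RR$ and $\eta>0$. There exist a smooth density $\rho_0$ with $\|\rho_0-1\|_{L^\infty}\le\eta$, a force $f\in C^\infty([0,1]\times\RR^n)$, and a solution $(\rho,\bu,\Pi)\in C^\infty([0,1)\times\RR^n)$ of \eqref{INS} with $\bu_0=0$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The functions $\rho-1$, $\bu$, $\Pi$ and $f$ are supported in a fixed compact set. If $n=3$, they are axisymmetric, $\bu$ and $f$ have no swirl, and this set does not meet the axis.
\item The functions $\rho$, $\bu$ and $\nabla_h\bu$ extend continuously to $t=1$.
\item For every $\alpha\in(0,1)$,
\[
\limsup_{t\to1}\|\rho(t)\|_{C^\alpha}=\infty,\qquad\text{and}\qquad\int_0^1\|\partial_z\bu_h(t)\|_{L^\infty}\,dt=\infty .
\]
\end{enumerate}
For $T<1$, this is the only solution with $(\rho-1,\bu)\in C([0,T];H^3)$ and $\nabla\Pi\in L^1(0,T;L^2)$. There is no such solution for $T=1$.
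\end{theorem}

\begin{remark}
The density satisfies the support hypotheses of \cite{MZ2}, and its variation is as small as the Boussinesq approximation could require. The theorems of \cite{DP,MZ2} are stated for $f=0$, but a force as above enters their vorticity estimates only as a smooth source. Part (ii) shows that, for the forced system \eqref{INS}, no bound on $\bu$ or $\nabla_h\bu$ is a continuation criterion.
\end{remark}

\begin{remark}
The proof needs the force, which supplies the kicks and the seeds and absorbs small errors. We do not settle the case $f=0$.
\end{remark}

Section \ref{S2} introduces the function classes and expands the equations near $z=0$. Section \ref{S3} contains the linear and nonlinear estimates for one layer. Theorem \ref{main} is proved in Section \ref{S4}. Two calculus lemmas are proved in the appendix.

\section{Preliminaries}\label{S2}

\subsection{Parameters and Gevrey classes}

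Given an integer $\nu\ge1$ and a large number $L$, we set
\begin{equation}\label{par}
\begin{gathered}
\lambda=L^{100},\quad \eps=\lambda^{-6},\quad G=\lambda\eps^{-2}=\lambda^{13},\quad\Lambda=\lambda^{40},\quad\mu=\lambda^{50},\\
k=\mu^{A},\quad\Theta=\Lambda/k,\quad D=k^{-5},\quad d=D^{M\nu},\quad I=[1-\eps,1].
\end{gathered}
\end{equation}
Exponents denoted by $\cc$ are absolute constants, independent of $A$, $M$ and $\nu$. We fix $A$ large compared with them, and then $M$ large. Constants $C$ may depend on $\nu$ and $g$, but never on $L$. We always assume that $L$ is large in terms of $\nu$ and $g$.

Fix a function $\chi$ of Gevrey class $2$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. All our flows are trivial outside $\mathcal K=[1,9]\times[-2,2]$. We may therefore modify $m$ away from $[1,9]$ so that it is Gevrey, positive, and constant near $\pm\infty$.

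We consider functions of $(t,x,z,y)$ with $y\in\RR/2\pi\mathbb Z$. We write $\av F$ for the mean of $F$ in $y$, and $F^\circ$ for its trace on $z=0$. Given a \emph{thickness} $\delta\in(0,\frac12)$, put
\[
z=\delta\sinh\zeta,\qquad \ell=\sqrt{z^2+\delta^2}=\delta\cosh\zeta,\qquad Z=\partial_\zeta=\ell\,\partial_z,\qquad \sA F=\frac1\ell\int_0^zF\,dz'.
\]
The symbol $\partial^\gamma$ always denotes derivatives in $(t,x,\zeta,y)$.

\begin{definition}
Let $\boldsymbol\mu=(\mu_t,\mu_x,\mu_\zeta,\mu_y)\in[1,\infty)^4$ be a list of \emph{costs}, and let $\varpi$ be a positive function. We write $F\in\GG(\varpi)$, and say that $F$ has \emph{size} $\varpi$, if
\[
|\partial^\gamma F|\le C^{1+|\gamma|}\,|\gamma|!^2\,\boldsymbol\mu^\gamma\,\varpi\qquad\text{for all }\gamma .
\]
The costs may be piecewise constant, nondecreasing functions of time.
\end{definition}

Sizes multiply under products, and $\partial_i$ multiplies the size by $\mu_i$. Gevrey bounds are stable, with uniform constants, under composition, under inversion of bi-Lipschitz maps, and under taking flows for bounded times \cite{Ko}. We apply these facts after rescaling each variable by its cost. If $\delta\le D_*$, then $\chi(z/D_*)$ and $\ell/D_*$ have size $1$ with unit costs on $|z|\le10D_*$. We also use the following immediate rule.
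\begin{quote}
(R) Suppose $F\in\GG(\varpi)$ and $|F|\le\varpi'$. If the costs of the variables on which $F$ depends are multiplied by at least $K\ge1$, then $F\in\GG(\varpi'+\varpi/K)$.
\end{quote}
A vector field $\partial_t+b^x\partial_x+b^\zeta\partial_\zeta+b^y\partial_y$ is \emph{tame with rate} $\kappa(t)$ if $\int\kappa\,dt\le C$ and
\begin{equation}\label{tame}
|\partial^\gamma b^i|\le C^{|\gamma|}\,|\gamma|!^2\,\kappa\,\boldsymbol\mu^\gamma/\mu_i\qquad\text{for all }\gamma\ne0,\ i\in\{x,\zeta,y\}.
\end{equation}

\subsection{Study of the flow near the plane $z=0$}

A \emph{flow} is a quadruple $(\rho,u,w,p)\in C^\infty([0,1]\times\RR^2)$ such that $(\rho-1,u,w,p)$ is supported in $\mathcal K$ at all times, $|\rho-1|\le\frac12$, $u_x+w_z=0$ and $D_t\rho=0$. Its \emph{force} $E=(E_1,E_2)$ is defined by \eqref{E}.

\begin{definition}
A flow is \emph{$(L,\nu)$-admissible} if the following hold for $t\in I$, with thickness $d$.
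\begin{enumerate}[\rm({A}1)]
\item $w^\circ=0$, and $|\partial^\gamma(\rho,u)|\le L^{1+|\gamma|}|\gamma|!^2$ for all $\gamma$.
\item $|\partial^\gamma(\rho-\rho^\circ,u-u^\circ)|\le\Theta L^{1+|\gamma|}|\gamma|!^2$ for all $\gamma$, when $|z|\le10D$.
\item $|Z\rho(1,5,0)|\ge\Theta/L$.
\item $|a^\circ|\le3-1/L$ and $a(1,5,0)\ge1+1/L$.
\end{enumerate}
\end{definition}

We now fix an admissible flow $(\bar\rho,\bar u,\bar w,\bar p)$. Define a phase $\Phi(t,x)$ on $I$ by
\[
\Phi_t+\bar u^\circ\Phi_x=0,\qquad\Phi(1,x)=x-5,
\]
and set
\[
\bar\sT=\partial_t+\bar u\partial_x+\bar w\partial_z,\qquad B=k\Phi_x(\bar u-\bar u^\circ),\qquad\sigma=\frac{\bar\rho^\circ}m,\qquad\beta=\bar u_x-\frac{m'}m\bar u .
\]
Note that $\bar w/\ell=-\sA\bar u_x$. In the variables $(L^2t,Lx)$, the field $\partial_t+\bar u^\circ\partial_x$ has unit Gevrey bounds and acts for a time $\eps L^2\le1$. Hence (A1), (A2), (A4) and Lemma \ref{LA1} give, on $I\times\{|z|\le10D\}$ and with all costs equal to $L^{10}$,
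\begin{equation}\label{coef}
\begin{gathered}
\sigma^{\pm1},\ \Phi_x^{\pm1},\ \bar a^\circ\in\GG(1),\qquad \bar u,\ \bar\rho_x,\ \bar w/\ell,\ \beta,\ \Phi_t\in\GG(L^{10}),\qquad|\Phi_x-1|\le\eps L^{10},\\
B,\ k(\bar\rho-\bar\rho^\circ),\ k(\bar u-\bar u^\circ),\ k(\bar a-\bar a^\circ),\ kZ\bar\rho,\ kZ\bar u\in\GG(\Lambda L^{10}).
\end{gathered}
\end{equation}

We look for new flows as functions of $(t,x,z,y)$ evaluated at $y=k\Phi$. On such profiles, $\partial_x$ and $D_t$ become
\[
\sD=\partial_x+k\Phi_x\partial_y,\qquad\cD=\partial_t+u\partial_x+w\partial_z+k\Phi_x(u-\bar u^\circ)\partial_y ,
\]
and $a$, $\mathcal V$, $E$ are defined accordingly. A \emph{profile flow} is a smooth quadruple of profiles on $I$ that is trivial outside $\mathcal K$, equals the given flow near $t=1-\eps$, and satisfies $\sD u+w_z=0$ and $\cD\rho=0$. Substituting $y=k\Phi$ in a profile flow gives a flow.

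Let $U=(\theta,v,\tilde v)$, where $v$ is independent of $y$ and $\av{\tilde v}=0$. Let $\Psi(t,x,y)$ have zero mean in $y$. We put $V=v+k^{-2}\tilde v$ and $W=\sD\Psi$, so that $\av W=0$, and we make the ansatz
\begin{equation}\label{ans}
\rho=\bar\rho+\frac\theta k,\qquad(u,w)=(\bar u+\psi_z,\ \bar w-\sD\psi),\qquad\psi=\frac1k\int_0^zV\,dz'-\Psi .
\end{equation}
We take $p=\bar p+q$ with $q=-\int_0^z(\mathcal V-\bar{\mathcal V})\,dz'$, so that $E_2=\bar E_2$. The remaining equations are measured by
\[
\FF(U,\Psi)=\big(k\,\cD\rho,\ k(E_1-\bar E_1)\big).
\]

\begin{lemma}\label{expand}
Let $\sT=\bar\sT+W\partial_z+B\partial_y$. For $|z|\le10D$ we have
\begin{align*}
\FF_1&=\sT\theta+\Phi_xv\,\theta_y+\bar\rho_xv+kW\bar\rho_z+k^{-1}\mathcal R_1,\\
\FF_2&=\bar a^\circ\theta+\sigma\big(\bar\sT v+\beta v+Wv_z+kW\bar u_z\big)-v_{xx}-\Phi_x^2\tilde v_{yy}+k^{-1}\mathcal R_2 .
\end{align*}
For any thickness $\delta\le d$, each $\mathcal R_i$ is a sum of at most $\cc$ terms. Each term is built from one or more of $\theta$, $v$, $\tilde v$, $W/\ell$ by at most $\cc$ of the following operations: products, $\partial_t$, $\partial_x$, $\partial_y$, $Z$, $\sA$, and multiplication by a coefficient of size $\mu^{\cc}$ built from the functions in \eqref{coef}.
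\end{lemma}

\begin{proof}
Put $\omega=-\ell\,\sA\sD V$, so that $u=\bar u+V/k$ and $w=\bar w+W+\omega/k$. Since $v$ does not depend on $y$, the expression $\sD V=V_x+k^{-1}\Phi_x\tilde v_y$ contains no positive power of $k$. We have the exact identities
\begin{align}
\cD&=\sT+\Phi_xV\partial_y+k^{-1}(V\partial_x+\omega\partial_z),\notag\\
k\,\cD\rho&=\cD\theta+V\bar\rho_x+(kW+\omega)\bar\rho_z,\notag\\
km(a-\bar a)&=\cD V+V\bar u_x+(kW+\omega)\bar u_z-\tfrac{m'}{2m}V(2\bar u+V/k),\label{acc}\\
k(E_1-\bar E_1)&=\bar a\theta+k\rho(a-\bar a)-\sD^2V+k\,\sD q,\notag\\
\sD^2V&=v_{xx}+\Phi_x^2\tilde v_{yy}+k^{-1}(2\Phi_x\tilde v_{xy}+\Phi_{xx}\tilde v_y)+k^{-2}\tilde v_{xx}.\notag
\end{align}
Write $\omega\partial_z=(\omega/\ell)Z$ and $W\partial_z=(W/\ell)Z$. By the second line of \eqref{coef}, the terms $\omega\bar\rho_z$ and $\omega\bar u_z$ carry a factor $1/k$. So do the errors made in replacing $\bar a$ by $\bar a^\circ$, $\rho$ by $\bar\rho^\circ$, and $V$ by $v$.

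Finally, $k\,\sD q=-k\ell\,\sA\sD(\mathcal V-\bar{\mathcal V})$. The difference $\mathcal V-\bar{\mathcal V}$ is a sum of terms of the stated form, multiplied by at most $k^2$. Thus $k\,\sD q$ carries a factor $k^4\ell$, which has size $k^4D=1/k$.
\end{proof}

\section{A priori estimates}\label{S3}

\subsection{Linear estimates}

Let $L'=1/d$ and $\nu'\in\{\nu,\nu+1\}$. Primed letters denote the parameters \eqref{par} attached to $(L',\nu')$. Let $N$ be the least positive integer such that
\begin{equation}\label{seed}
s_0:=\Theta'\lambda^{-N-1}\le(d')^{\nu+1}.
\end{equation}
All these quantities are fixed powers of $L$, so $N$ is bounded in terms of $\nu$. Put
\[
t_j=1-\eps+\frac{j\eps}{N+1},\qquad K_j=[t_j,t_j+\mu^{-1}],\qquad\vartheta_j(t)=\mu\,\vartheta(\mu(t-t_j)),
\]
where $\vartheta\ge0$ is a Gevrey function of integral $1$, compactly supported in $(0,1)$. By (A3), the number $h=G/\big(kd\,\bar\rho_z(1,5,0)\big)$ satisfies $|h|\le GL/\Lambda\le\lambda^{-26}$.

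We now fix $\Psi=\Psi_\rI+\Psi_\rII$, where
\[
\Psi_\rI=\frac{hd}{k\Phi_x}\,\chi(\lambda^2\Phi)\,\vartheta_0\cos y,\qquad
\Psi_\rII=\frac{d'}{k\Phi_x}\,\chi(2x-10)\sum_{j=1}^N\vartheta_j\sin y .
\]
The corresponding vertical velocities are supported in $4\le x\le6$, and
\begin{equation}\label{W}
\begin{aligned}
W_\rI&=-hd\,\big[\chi(\lambda^2\Phi)\vartheta_0\sin y+\GG(\mu^2/k)\big],\\
W_\rII&=d'\Big[\chi(2x-10)\sum_{j=1}^N\vartheta_j\cos y+\GG(\mu^2/k)\Big].
\end{aligned}
\end{equation}

The estimates are used in two \emph{settings}, one for the ripple and one for the thin layer.
\begin{center}
\begin{tabular}{l|c|c}
&Setting I&Setting II\\\hline
thickness $\delta$, width $D_*$&$d,\ D$&$d',\ D'$\\
time interval&$[t_0,1]$&$[t_0+\mu^{-1},1]$\\
kicks, and their velocity $W_*$&$K_0$;\ $W_\rI$&$K_1,\dots,K_N$;\ $W_\rII$\\
cycles&one&$[t_j,t_{j+1}]$, $0\le j\le N$\\
gain $\hat\lambda$, envelope $\cA(t)$&$\lambda^2$;\ $1$&$\lambda$;\ $\lambda^j$ on cycle $j$\\
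$(\mu_x,\mu_\zeta)$&$(\lambda^2,\lambda^2)$ on $K_0$, then $(\mu,\mu)$&$(\mu,1)$
\end{tabular}
\end{center}
In both settings $\mu_t=\mu^2$ and $\mu_y=1$, and we work on the strip $|z|\le10D_*$. We put $\kappa=\mu$ on the kicks of the setting and $\kappa=1/\eps$ elsewhere. We use the weight
\[
\varpi=\frac{e^{-L\phi(x)}}{\cosh\zeta},\qquad\phi(x)=1-\chi(x-5).
\]
By Lemma \ref{LA1}, the sizes in \eqref{coef} are valid in both settings. In setting II we also have $B\in\GG(1)$.

We call $U^*=(\theta^*,v^*,\tilde v^*)$ a \emph{base} if
\[
U^*\in\GG(\mu^2),\qquad v^*\in\GG(1),\qquad\theta^*_y\in\GG(\hat\lambda\eps^{-2}).
\]
Given a base, set $\sT_*=\bar\sT+W_*\partial_z+(B+\Phi_xv^*)\partial_y$.

\begin{lemma}\label{Ltame}
In each setting, $\bar\sT$ and $\sT_*$ are tame with rate $\kappa$, and $|b^\zeta|+L|b^x|\le C\kappa$. This remains true if $W_*$ is multiplied by a function of size $1$, if a term of size $1$ is added to $b^y$, or if terms of size $k^{-1/2}$ are added to all coefficients.
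\end{lemma}

\begin{proof}
Any contribution to $b^i$ of size $\kappa/\mu_i$ satisfies \eqref{tame}. This covers the added terms, $\bar u-\bar u^\circ$, and $\Phi_xv^*$. It covers $W_*/\ell$, which has size $\mu|h|\le\mu\lambda^{-2}$ in setting I and size $\mu$ in setting II. It also covers $\bar w/\ell$ and $B$ in setting II, and $B$ on $K_0$.

The remaining contributions are $\bar u^\circ$, and in setting I the function $\bar w/\ell$, and $B$ after $K_0$. They do not depend on $y$, and their derivatives cost only $L^{10}$. For the first two, \eqref{tame} follows from $L^{20}\le\kappa$. For $B$ it follows from $\Lambda L^{20}\le\mu$. The last bound is clear from the same sizes.
\end{proof}

The principal part of the linearization of $\FF$ at a base is
\[
\LL U=\Big(\sT_*\theta+(\Phi_x\theta^*_y+\bar\rho_x)v,\quad\bar a^\circ\theta+\sigma(\bar\sT v+\beta v+W_*v_z)-v_{xx}-\Phi_x^2\tilde v_{yy}\Big).
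\]
For $s>0$ we write
\begin{align*}
U\in\XX(s)&\quad\text{if}\quad\hat\lambda^{-1}\theta,\ \eps^{-1}v,\ \mu^{-2}\tilde v\in\GG(s\cA\varpi),\\
F=(F_1,F_2)\in\YY(s)&\quad\text{if}\quad\eps F_1,\ F_2\in\GG(s\cA\varpi).
\end{align*}
All sources, and all solutions constructed below, vanish near the initial time of the setting.

\begin{proposition}\label{lin}
Let $F\in\YY(s)$ be supported in $|z|\le2D_*$. Then $\LL U=F$ has a solution $U=\LL^{-1}F\in\XX(s)$, supported in $|z|\le3D_*$.
\end{proposition}

\begin{proof}
Taking the mean of the second equation gives the closed system
\begin{equation}\label{red}
\sT_*\theta+(\Phi_x\theta^*_y+\bar\rho_x)v=F_1,\qquad
\bar\sT v+\beta v-\sigma^{-1}v_{xx}+\sigma^{-1}\bar a^\circ\av\theta=\sigma^{-1}\av{F_2}.
\end{equation}
This is a linear transport--diffusion system with smooth coefficients and zeroth-order coupling, so it has a unique smooth bounded solution. There is no diffusion in $z$, and the total vertical displacement is at most $C(\eps\lambda D_*+\delta)\ll D_*$. This gives the statement on the support.

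Take $\xi=\int_5^x\sqrt\sigma\,dx'$ as the horizontal variable. Since $\xi_x^{\pm1}\in\GG(1)$ and $\mu_t\ge\lambda\mu_x$, this does not change the classes $\GG$. It turns $\sigma^{-1}\partial_x^2$ into $\partial_\xi^2$ plus a first-order term. The new horizontal drift is a function of $(t,x)$ of size and cost at most $L^{20}$, plus a term of size $\mu/k$. So Lemma \ref{Ltame} still holds, and Lemma \ref{LA2} applies with the weight $\varpi$. With the norms of that lemma, put
\[
Y=\|\theta\|_t+\eps^{-1}\|v\|_t,\qquad X=\|\av\theta\|_t+\eps^{-1}\|v\|_t\le Y .
\]

Consider one cycle, and let $Y_0$ be the value of $Y$ at its start. During the kick,
\[
Y'\le C(\mu+\hat\lambda/\eps)Y+Cs\cA/\eps .
\]
The kick lasts $1/\mu$ and $\hat\lambda/\eps\le\mu$, so $Y\le C(Y_0+s\cA)$ there.

On the rest of the cycle $W_*=0$. The mean of the first equation in \eqref{red} is then $\bar\sT\av\theta+\bar\rho_xv=\av{F_1}$, in which the large coefficient $\theta^*_y$ does not appear. Therefore
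\[
X'\le C\eps^{-1}(X+s\cA),\qquad\frac d{dt}\|\theta\|_t\le C\eps^{-1}\big(\|\theta\|_t+\hat\lambda X+s\cA\big).
\]
Hence $X\le C(Y_0+s\cA)$ and $Y\le C\hat\lambda(Y_0+s\cA)$ on the whole cycle. The envelope $\cA$ is multiplied by $\hat\lambda$ from one cycle to the next, and the number of cycles is bounded. By induction, $Y_0\le Cs\cA$ on every cycle. This gives the bounds for $\theta$ and $v$.

Finally, $\Phi_x^2\tilde v_{yy}$ must equal the mean-free part of $\bar a^\circ\theta+\sigma(W_*/\ell)Zv-F_2$. This determines $\tilde v$ and shows that it has size $\mu^2s\cA\varpi$.
\end{proof}

\subsection{Nonlinear estimates}

\begin{proposition}\label{nonlin}
Let $U^*$ be a base, and let $S\in\YY(s)$ with $s\hat\lambda\max\cA\le1$. Then there is $U\in\XX(s)$ such that
\[
\FF(U^*+U,\Psi)-\FF(U^*,\Psi)-S\in\GG(\delta^{\nu+1})\qquad\text{for }|z|\le D_*,
\]
and $U-\LL^{-1}\big(\chi(z/D_*)S\big)\in\XX(s/L)$.
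\end{proposition}

\begin{proof}
Write $\FF(U^*+U,\Psi)-\FF(U^*,\Psi)=\LL U+\NN(U)$. By Lemma \ref{expand}, $\NN(U)$ is the sum of $(\Phi_xv\theta_y,0)$, of $k^{-1}[\mathcal R(U^*+U)-\mathcal R(U^*)]$ and, in setting I only, of $(W_\rII\theta_z,\sigma W_\rII v_z)$. We claim that
\begin{equation}\label{contr}
U,U'\in\XX(s),\quad U-U'\in\XX(s')\quad\Longrightarrow\quad\NN(U)-\NN(U')\in\YY(s'/L).
\end{equation}
The quadratic term contributes $\YY(\eps^2s')$, because $\mu_y=1$ and $s\hat\lambda\cA\le1$. Every term in the difference of the remainders contains one factor from $U-U'$, and its other factors have size $\mu^\cc$. By Lemma \ref{LA1}, each application of $\sA$ loses only $\log(1/\delta)\le\mu$. So the remainders contribute $\YY(\mu^\cc s'/k)$. The same holds for the last terms, since in setting I the function $W_\rII/\ell$ has size $\mu d'/d\le1/k$. As $A$ is large, \eqref{contr} follows.

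Set $U_0=0$ and $U_{j+1}=\LL^{-1}\big[\chi(z/D_*)(S-\NN(U_j))\big]$. Proposition \ref{lin} and \eqref{contr} give $U_{j+1}-U_j\in\XX(sL^{-j})$, with constants depending on $j$. For $|z|\le D_*$,
\[
\LL U_J+\NN(U_J)-S=\NN(U_J)-\NN(U_{J-1})\in\YY(sL^{-J}).
\]
Since $\delta$ is a fixed power of $L$, we may take $U=U_J$ with $J$ depending only on $\nu$.
\end{proof}

The next proposition localizes an approximate solution and restores exact conservation of mass. In setting I, the \emph{previous flow} is the admissible flow, and $(U^-,\Psi^-)=(0,0)$. In setting II, it is a profile flow whose density and velocity have the form \eqref{ans} on the strip, with a base $U^-$ and with $\Psi^-=\Psi$.

\begin{proposition}\label{close}
Let $U^+\in\GG(s_+\mu^2\varpi)$ and $v^+\in\GG(1)$, where $s_+=1$ in setting I and $s_+\le1$ in setting II. Assume that $U^+$ vanishes near the initial time, and that
\begin{equation}\label{res}
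\FF(U^-+U^+,\Psi)-\FF(U^-,\Psi^-)\in\GG(\delta^{\nu+1})\qquad\text{for }|z|\le D_* .
\end{equation}
Then there is a profile flow that differs from the previous one only for $|z|\le3D_*$ and on the time interval of the setting, with the following properties.
\begin{enumerate}[\rm(i)]
\item For $|z|\le D_*/2$, its density and velocity have the form \eqref{ans}, with $\Psi$ and
\[
U=U^-+\chi\big(\tfrac{x-5}2\big)U^++(ke,0,0),\qquad e\in\GG(\delta^{1/2}).
\]
\item The increments of $\rho$ and $u$ have size $s_+\mu^\cc/k+\delta^{1/2}$. Those of $w$, $\sD u$ and $\sD w$ have size $\mu^\cc/k$.
\item After the substitution $y=k\Phi$, the increment of the force is at most $1/(2L)$ in $C^\nu([0,1]\times\RR^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi^+$ and $q^+$ be the increments of $\psi$ and $q$ when $(U^-,\Psi^-)$ is replaced by $(U^-+U^+,\Psi)$. Then $\psi^+/\ell\in\GG(s_+\mu^\cc\varpi/k)$ and $q^+/\ell\in\GG(k^\cc\varpi)$. Put
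\[
\chi_*=\chi\big(\tfrac{x-5}2\big)\,\chi(2z/D_*).
\]
We add $\chi_*\psi^+$ to the stream function, $\chi_*q^+$ to the pressure, and $\chi_*\theta^+/k$ to the density. Call the resulting density $\hat\rho$. The increment of $u$ is $\chi_*V^+/k+\psi^+\partial_z\chi_*$. On the support of $\partial_z\chi_*$ we have $\varpi\le2\delta/D_*$, which is smaller than $k^{-\cc}$. Together with $\ell\le11D$, this gives the velocity bounds in (ii). It also shows, by Lemma \ref{Ltame}, that the new field $\cD$ is tame.

Let $\mathcal E$ denote $\cD\hat\rho$, or the increment of $E_1$ or $E_2$ computed with $\hat\rho$. It is supported in $|z|\le D_*$. Where $3\le x\le7$ and $|z|\le D_*/2$, it has size $\delta^{\nu+1}$ by \eqref{res}. Everywhere it has size $k^\cc\varpi$, since each of its terms contains one of the increments. Now $k^\cc\varpi\le k^\cc e^{-L}\le\delta^{\nu+1}$ for $x\notin[3,7]$, and $k^\cc\varpi\le\delta^{1/2}$ for $|z|\ge D_*/2$. Since $\ell\ge\delta$, we conclude that
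\[
\mathcal E\in\GG(\varpi_1),\qquad\varpi_1=\delta^{1/2}(\ell/D_*)^\nu .
\]

Solve $\cD e=-\cD\hat\rho$ with zero initial data, and put $\rho=\hat\rho+e$. Then $\cD\rho=0$, and $e$ is supported in $\mathcal K\cap\{|z|\le3D_*\}$. Since $|\cD\varpi_1|\le C\kappa\varpi_1$, Lemma \ref{LA2} gives $e\in\GG(\varpi_1)$. This proves (i) and (ii).

Adding $e$ changes the force by $e\,(a,\cD w+g)$. So the total increment of the force has size $k^\cc\varpi_1$. After the substitution $y=k\Phi$, a derivative in $t$ or $x$ costs at most $k^2$, and $\partial_z=\ell^{-1}Z$ costs at most $\mu/\ell$. The $C^\nu$ norm of the increment is therefore at most $C\delta^{1/2}k^{\cc+2\nu}D_*^{-\nu}$. Since $\delta\le D_*^{M\nu}$ and $k\le1/D_*$, this is below $1/(2L)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S4}

The theorem is obtained by iterating the following proposition.

\begin{proposition}\label{step}
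For each $\nu\ge1$ there is $L_*(\nu)$ with the following property. Let $L\ge L_*(\nu)$, $L'=1/d$ and $\nu'\in\{\nu,\nu+1\}$. For every $(L,\nu)$-admissible flow there is an $(L',\nu')$-admissible flow that coincides with it for $t\le1-\eps$. The two forces differ by at most $1/L$ in $C^\nu([0,1]\times\RR^2)$. The functions $\rho,u,w,u_x,w_x$ differ by at most $1/L$ in $L^\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: the ripple.} We work in setting I. Let $v^*=0$, and solve
\[
\sT_*\theta^*=-\chi(z/D)\,kW_\rI\bar\rho_z
\]
with zero initial data. The source equals $-\chi(z/D)(W_\rI/\ell)\,kZ\bar\rho$. It is supported in $K_0$ and has size $\mu|h|\Lambda L^{10}\varpi\le\mu\lambda G\varpi$. By Lemma \ref{LA2}, $\theta^*\in\GG(\lambda G\varpi)$.

On $K_0$ we have $\mu_\zeta=\lambda^2$, so $W_\rI\theta^*_z$ has size $\mu|h|\lambda^3G\varpi\le\mu\lambda^{-10}\varpi$. Since $\bar\sT\av{\theta^*}=-\av{W_\rI\theta^*_z}$, it follows that
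\begin{equation}\label{mean}
\av{\theta^*}\in\GG(\lambda^{-10}\varpi).
\end{equation}

On $z=0$, both $B$ and $\bar w$ vanish. On the support of $\chi(\lambda^2\Phi)$ we have $|x-5|+|t-1|\le C\lambda^{-2}$. By \eqref{coef}, rule (R) and the choice of $h$, on this set
\[
hk(Z\bar\rho)^\circ=G+\GG(G\lambda^{-3/2}).
\]
Using \eqref{W}, we find that $(\partial_t+\bar u^\circ\partial_x)(\theta^*)^\circ$ equals $G\chi(\lambda^2\Phi)\vartheta_0\sin y$, up to an error of size $\mu G\lambda^{-3/2}$ supported in $K_0$. The phase $\Phi$ is transported by $\bar u^\circ$. Hence, after $K_0$,
\begin{equation}\label{rip}
(\theta^*)^\circ=G\chi(\lambda^2\Phi)\sin y+\GG(G\lambda^{-3/2}).
\end{equation}

Define $\tilde v^*$ by
\[
\Phi_x^2\tilde v^*_{yy}=\bar a^\circ(\theta^*-\av{\theta^*})+\sigma kW_\rI\bar u_z .
\]
Then $U^*=(\theta^*,0,\tilde v^*)\in\GG(\mu^2\varpi)$ is a base. By Lemma \ref{expand}, for $|z|\le D$ we have $\FF(U^*,\Psi)=-S$, where
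\[
-S=\Big(W_\rII(\theta^*_z+k\bar\rho_z),\ \bar a^\circ\av{\theta^*}+\sigma kW_\rII\bar u_z\Big)+k^{-1}\mathcal R(U^*).
\]
By \eqref{mean}, $S\in\YY(\lambda^{-10})$. Proposition \ref{nonlin} provides a correction $U\in\XX(\lambda^{-10})$. Proposition \ref{close}, applied with $U^+=U^*+U$, then gives a profile flow. Near $z=0$ it has the form \eqref{ans} with some $U^\rI=(\theta^\rI,v^\rI,\tilde v^\rI)$.

We pass to setting II by Lemma \ref{LA1}(ii). From \eqref{rip}, \eqref{coef} and rule (R), on the strip $|z|\le10D'$ we get
\begin{equation}\label{rip2}
\Phi_x\theta^\rI_y=G\chi(\lambda^2\Phi)\cos y+\GG(G\lambda^{-3/2}),\qquad v^\rI\in\GG(1).
\end{equation}
In particular, $U^\rI$ is a base in setting II.

\smallskip
\emph{Step 2: the echoes.} Let $\alpha_0=(\bar a^\circ/\sigma)(1,5)$. By (A4), it lies between two positive absolute constants. Let $P$ be a nonzero Gevrey function with compact support, and put
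\[
b(t)=\chi\Big(\frac{10(N+1)(t-t_0)}\eps-5\Big).
\]
This function is supported between $K_0$ and $t_1$. Consider the model system, with zero initial data,
\begin{equation}\label{model}
\hat\theta_t+d'\sum_{j=1}^N\vartheta_j\cos y\;\hat\theta_z+G\cos y\;\hat v=0,\qquad\hat v_t+\alpha_0\av{\hat\theta}=b(t)P(z/d').
\end{equation}
Its solution is supported in $|z|\le Cd'$. The proof of Proposition \ref{lin} shows that $\hat\theta\in\GG(\lambda\cA)$ and $\hat v\in\GG(\eps\cA)$.

Define $P_0=P$ and $P_j(s)=\av{\cos y\,P_{j-1}(s-\cos y)}$. We claim that, in $C^1$ with respect to $z/d'$,
\begin{equation}\label{grow}
\hat\theta(t_{j+1})=\lambda^{j+1}\big(c_j\cos y\,P_j(z/d')+O(\lambda^{-1})\big),\qquad C^{-1}\le|c_j|\le C .
\end{equation}
On the first cycle $\av{\hat\theta}=0$, and two integrations in time give \eqref{grow} for $j=0$. Assume \eqref{grow} for $j-1$. During $K_j$, the function $\hat\theta$ is translated in $z$ by $d'\cos y$, up to an error $O(\lambda^{j-1})$. So at the end of $K_j$,
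\[
\av{\hat\theta}=\lambda^j\big(c_{j-1}P_j(z/d')+O(\lambda^{-1})\big),\qquad\hat v=O(\eps\lambda^{j-1}).
\]
Until $t_{j+1}$ the mean $\av{\hat\theta}$ is constant in time, and $\hat v=-\alpha_0(t-t_j)\av{\hat\theta}+O(\eps\lambda^{j-1})$. We integrate $\hat\theta_t=-G\cos y\,\hat v$ and use $G\eps^2=\lambda$. This gives \eqref{grow} with $c_j=\alpha_0c_{j-1}/(2(N+1)^2)$.

The Fourier transform of $P_N$ is that of $P$ multiplied by $\av{\cos y\,e^{-i\xi\cos y}}^N$. This factor is an entire function of $\xi$ that is not identically zero. Hence $P_N$ is a nonzero function with compact support. After translating $P$, by an amount depending only on $N$, we may assume that $P_N'(0)\ne0$.

We return to the true system in setting II, with base $U^\rI$. Put $\chi_1=\chi(2\lambda^2\Phi)$; note that $\chi(\lambda^2\Phi)=1$ on its support. With $s_0$ from \eqref{seed}, take
\[
S=\big(0,\ s_0\,\sigma\chi_1\,b(t)P(z/d')\big)\in\YY(s_0).
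\]
The pair $s_0\chi_1(\hat\theta,\hat v)$ solves \eqref{red} with source $S$, up to an error in $\YY(s_0\lambda^{-1/2})$. To check this, we list the errors in units of $s_0\cA\varpi$, those of the first equation being multiplied by $\eps$.
\begin{itemize}
\item The error in \eqref{rip2} contributes $\eps^2G\lambda^{-3/2}=\lambda^{-1/2}$.
\item The variation of $\bar a^\circ/\sigma$ on the support of $\chi_1$ contributes $L^{10}\lambda^{-2}\cdot\lambda\le\lambda^{-1/2}$.
\item The viscous term contributes $\eps\lambda^4=\lambda^{-2}$.
\item The terms containing $\bar w\partial_z$, $(B+\Phi_xv^\rI)\partial_y$, $\bar\rho_x$ or $\beta$ contribute at most $\eps\lambda^2$.
\item The error in \eqref{W}, and $\bar\sT\chi_1=(\bar u-\bar u^\circ)\partial_x\chi_1$, contribute $\mu^\cc/k$.
\end{itemize}

We have $s_0\lambda\max\cA=\Theta'\le1$, so Proposition \ref{nonlin} applies. It gives $U^+\in\XX(s_0)$. By Proposition \ref{lin} and the comparison just made,
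\[
\theta^+-s_0\chi_1\hat\theta\in\GG(s_0\lambda\cA/L).
\]
Recall that $\mu_\zeta=1$ in this setting, and that $k\Phi(1,5)=0$. Thus \eqref{grow} gives, at the point $(t,x,z,y)=(1,5,0,0)$,
\begin{equation}\label{low}
|Z\theta^+|\ge C^{-1}\Theta' .
\end{equation}
By \eqref{seed}, the seed $S$ itself has size $(d')^{\nu+1}$, so \eqref{res} holds. We apply Proposition \ref{close} with $s_+=\Theta'$ and substitute $y=k\Phi$. This defines the new flow.

\smallskip
\emph{Step 3: admissibility.} The bounds on the differences follow from the two applications of Proposition \ref{close}. Since $\eps'\ll\eps/(N+1)$, the interval $I'$ meets no kick, and so $w^\circ=0$ on $I'$.

By Lemma \ref{LA1}(ii) and Proposition \ref{close}(ii), the new $\rho$ and $u$ have size at most $\mu^\cc$ with thickness $d'$. After the substitution $y=k\Phi$, their costs are at most $k^2$. Since $L'=k^{5M\nu}$, all constants are absorbed and (A1) holds.

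On $|z|\le10D'$, the density and horizontal velocity of Step 1 differ from their traces by terms of size $\mu^\cc D'/d\le\Theta'$. The increments of Step 2 have size $\Theta'\mu^\cc/k+(d')^{1/2}\le\Theta'$. This gives (A2).

At $(1,5,0)$, the thin layer contributes at least $\Theta'/(Ck)$ to $|d'\partial_z\rho|$, by \eqref{low}. The other contributions are at most $C(\mu^\cc d'/d+(d')^{1/2})$, which is much smaller. This gives (A3).

Finally, \eqref{acc} shows that $|a^\circ-\bar a^\circ|\le\mu^\cc/k\le1/L-1/L'$. This gives (A4).
\end{proof}

We can now prove Theorem \ref{main}. To start the induction, take $\nu=1$, $p=0$ and
\[
(u,w)=(\psi_z,-\psi_x),\qquad\psi=2t(t-1)\,m(x)\chi(x-5)\,z\chi(z).
\]
Let $\rho$ be transported by this field, with
\[
\rho(1,x,z)=1+\Theta\,\chi(x-5)\,\frac zd\,\chi\Big(\frac zd\Big).
\]
In the variables $(t,x,\zeta)$ the field has size $1$ with unit costs, so $\rho-1\in\GG(\Theta)$ with unit costs. Moreover $w^\circ=0$, $u=u^\circ$ for $|z|\le1$, $Z\rho(1,5,0)=\Theta$, and $a^\circ=2\chi(x-5)+O(\eps)$ on $I$, with $a(1,5,0)=2$. Hence this flow is $(L_1,1)$-admissible for large $L_1$. We take $L_1\ge L_*(1)$ so large that $\|\rho-1\|_{L^\infty}\le2\Theta\le\eta$. The velocity vanishes at $t=0$.

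Apply Proposition \ref{step} repeatedly, starting from $(L_1,\nu_1)=(L_1,1)$. At step $i$ the number $L_{i+1}=1/d_i\ge L_i^2$ is determined by $(L_i,\nu_i)$. We choose $\nu_{i+1}=\nu_i+1$ if $L_{i+1}\ge L_*(\nu_i+1)$, and $\nu_{i+1}=\nu_i$ otherwise. Then $L_i\ge L_*(\nu_i)$ for all $i$, $\nu_i\to\infty$, and $\sum1/L_i<\infty$.

The sequence of flows is constant on $[0,1-\eps_i]$ from index $i$ on. It therefore defines a smooth solution on $[0,1)$. The forces converge in $C^\nu([0,1]\times\RR^2)$ for every $\nu$, and $\rho,u,w,u_x,w_x$ converge uniformly. Since $\mathcal K$ stays away from $x=0$, going back to the original variables gives a smooth force $f$, together with (i) and (ii).

For (iii), use (A2) and (A3) for the $i$-th flow, and drop the index. At $t=1-\eps$, $x=5$ and $0\le\zeta\le L^{-5}$,
\[
|Z\rho-Z\rho(1,5,0)|\le4\Theta L^3(\eps+L^{-5})\le\frac\Theta{2L}.
\]
Thus $\rho(1-\eps,5,\cdot)$ varies by at least $\Theta L^{-6}/2\ge k^{-2}$ on $[0,d]$. At this time the $i$-th flow agrees with the final solution. Consequently
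\[
\|\rho(1-\eps_i)\|_{C^\alpha}\ge k_i^{-2}d_i^{-\alpha}=k_i^{5\alpha M\nu_i-2}\longrightarrow\infty .
\]
By the transport equation, $\int_0^1\|\nabla\bu\|_{L^\infty}dt=\infty$. The derivatives $\nabla_h\bu$ and $\partial_zu_z=-\operatorname{div}_h\bu_h$ are bounded, so the divergence comes from $\partial_z\bu_h$.

It remains to prove uniqueness. Let $(\tilde\rho,\tilde\bu,\tilde\Pi)$ be a solution in the stated class on $[0,T]$, with $T<1$. Put $\delta\rho=\tilde\rho-\rho$, and define $\delta\bu$ and $\delta\Pi$ in the same way. Then
\begin{align*}
\tilde\rho(\partial_t+\tilde\bu\cdot\nabla)\delta\bu-\Delta_h\delta\bu+\nabla\delta\Pi&=-\delta\rho\,(\partial_t\bu+\bu\cdot\nabla\bu+ge_n)-\tilde\rho\,\delta\bu\cdot\nabla\bu,\\
(\partial_t+\tilde\bu\cdot\nabla)\delta\rho&=-\delta\bu\cdot\nabla\rho .
\end{align*}
We have $\frac12\le\tilde\rho\le\frac32$, and $(\rho,\bu)$ has bounded derivatives on $[0,T]$. The energy estimate for $\int(\tilde\rho|\delta\bu|^2+|\delta\rho|^2)$ and Gronwall's lemma give $\delta\bu=0$ and $\delta\rho=0$. A solution in this class on $[0,1]$ would therefore agree with ours on $[0,1)$. Its density would be bounded in $C^1$, contradicting (iii). \qed

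\appendix
\section{Appendix}

We prove here the two lemmas on the classes $\GG$ used above.

\begin{lemma}\label{LA1}
Let $\varpi_0$ be a weight independent of $z$.
\begin{enumerate}[\rm(i)]
\item The operator $\sA$ preserves $\GG(\varpi_0)$. For $|z|\le2$, it maps $\GG(\varpi_0/\cosh\zeta)$ into $\GG(\log(1/\delta)\varpi_0/\cosh\zeta)$.
\item Let $F\in\GG(\varpi_0)$ with thickness $\delta$, and let $\delta'\le\delta$. Then $F\in\GG(\varpi_0)$ with thickness $\delta'$ and the same costs. Suppose also that $\delta'\le D'\le\delta/(100\mu_\zeta)$. Then on $|z|\le10D'$ the cost $\mu_\zeta$ may be replaced by $1$, and with this cost $F-F^\circ$ has size $\varpi_0\mu_\zeta D'/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have
\[
\sA F=\frac1{\cosh\zeta}\int_0^\zeta F\cosh\zeta'\,d\zeta',
\]
and $|\zeta|\le C\log(1/\delta)$ for $|z|\le2$. This gives the bounds for derivatives in $t,x,y$, which commute with $\sA$. Derivatives in $\zeta$ are estimated inductively from $Z\sA F=F-\tanh\zeta\,\sA F$, since $|Z^j\tanh\zeta|\le C^jj!$.

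(ii) Let $\zeta'$ be the variable attached to $\delta'$, and let $\tau=\delta'/\delta$. Then
\[
\Big(\frac{d\zeta}{d\zeta'}\Big)^2=\frac{\tau^2\cosh^2\zeta'}{1-\tau^2+\tau^2\cosh^2\zeta'} .
\]
For $|\operatorname{Im}\zeta'|\le\pi/8$ we have $\operatorname{Re}\cosh^2\zeta'>0$. So $d\zeta/d\zeta'$ is holomorphic and bounded by $1$ in this strip. The first assertion follows by composition.

On $|z|\le10D'$, Cauchy's estimate bounds the $j$-th derivative of $\mu_\zeta\zeta=\mu_\zeta\operatorname{arsinh}(\tau\sinh\zeta')$ by $C^{j+1}j!\,\mu_\zeta D'/\delta$, for all $j\ge0$. Every term of the chain rule for a $\zeta'$-derivative of $F$ contains at least one such factor. The mean value theorem gives the same gain for $F-F^\circ$ and for its derivatives in $t,x,y$.
\end{proof}

\begin{lemma}\label{LA2}
Let $\mathcal P=\partial_t+b\cdot\nabla_{x,\zeta,y}-\iota\,\partial_x^2$ with $\iota\in\{0,1\}$. Assume that its first-order part is tame with rate $\kappa$, and that $|\mathcal P\varpi|\le C\kappa\varpi$. For smooth $F$ with bounded derivatives and compact support in $z$, put
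\[
N_j(t)=\max_{|\gamma|=j}\,\sup_{x,z,y}\frac{|\partial^\gamma F|}{\boldsymbol\mu^\gamma\varpi},\qquad
\|F\|_t=\sum_{j\le J}\frac{R(t)^j}{j!^2}N_j(t),\qquad R(t)=R_0e^{-C_1\int^t\kappa}.
\]
If $R_0$ is small and $C_1$ is large, then, uniformly in $J$,
\[
\frac d{dt}\|F\|_t\le C\kappa\|F\|_t+\|\mathcal PF\|_t,\qquad\text{and}\qquad\|HF\|_t\le Cs\|F\|_t\quad\text{for }H\in\GG(s).
\]
In particular, if $F$ vanishes near the initial time and $\mathcal PF\in\GG(\kappa\varpi)$, then $F\in\GG(\varpi)$.
\end{lemma}

\begin{proof}
The product estimate follows from the Leibniz rule. Let $N_j^{\mathcal P}$ be defined like $N_j$, with $\mathcal PF$ in place of $F$. We apply $\partial^\gamma$ to $\mathcal PF$, estimate the commutator by \eqref{tame}, and use the maximum principle with a multiple of $\varpi$ as barrier. In the sense of upper derivatives,
\[
N_j'\le C\kappa N_j+N_j^{\mathcal P}+C\kappa\sum_{i=1}^j\binom jiC^ii!^2N_{j-i+1}.
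\]
Put $l=j-i+1$. Since $\binom ji\ge l$, we have
\[
\binom ji\frac{i!^2\,l!^2}{j!^2}=l^2\Big/\binom ji\le l .
\]
Multiply the inequality for $N_j'$ by $R^j/j!^2$ and sum over $j\le J$. If $CR_0\le\frac12$, the last term contributes at most $C\kappa\sum_{l\le J}lR^lN_l/l!^2$. This is absorbed by the terms coming from $R'=-C_1\kappa R$.

At a time where the costs increase, the norm can only decrease. Since $\int\kappa\le C$, the radius $R$ is bounded below. The last assertion follows from Gronwall's lemma, letting $J\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGZ} H. Abidi, G. Gui and P. Zhang, Global well-posedness of 2-D incompressible anisotropic Navier--Stokes equations with variable density, arXiv:2603.16409.
\bibitem{AHK} H. Abidi, T. Hmidi and S. Keraani, On the global regularity of axisymmetric Navier--Stokes--Boussinesq system, Discrete Contin. Dyn. Syst. 29 (2011).
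\bibitem{AZ} H. Abidi and P. Zhang, Global smooth axisymmetric solutions of 3-D inhomogeneous incompressible Navier--Stokes system, arXiv:1409.2953.
\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, preprint (2026).
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing, arXiv:2609.16470.
\bibitem{CDGG} J.-Y. Chemin, B. Desjardins, I. Gallagher and E. Grenier, Fluids with anisotropic viscosity, M2AN 34 (2000).
\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}$ force, arXiv:2605.29866.
\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.
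\bibitem{DP} R. Danchin and M. Paicu, Global existence results for the anisotropic Boussinesq system in dimension two, Math. Models Methods Appl. Sci. 21 (2011).
\bibitem{IE} Finite-time blow-up of smooth solutions to the two-dimensional inhomogeneous incompressible Euler equations, preprint, arXiv:2612.20340.
\bibitem{GPY} J. Gao, L. Peng and Z. Yao, Well-posedness and exponential stability of the inhomogeneous anisotropic incompressible Navier--Stokes equation with far-field vacuum in two-dimensional whole space, arXiv:2306.09691.
\bibitem{GOM} R. W. Gould, T. M. O'Neil and J. H. Malmberg, Plasma wave echo, Phys. Rev. Lett. 19 (1967).
\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GWX} Z. Guo, Y. Wang and C. Xie, Global strong solutions to the inhomogeneous incompressible Navier--Stokes system in the exterior of a cylinder, arXiv:2004.00236.
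\bibitem{HR} T. Hmidi and F. Rousset, Global well-posedness for the Navier--Stokes--Boussinesq system with axisymmetric data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).
\bibitem{Ko} H. Komatsu, The implicit function theorem for ultradifferentiable mappings, Proc. Japan Acad. Ser. A 55 (1979); Ultradifferentiability of solutions of ordinary differential equations, ibid. 56 (1980).
\bibitem{LS} O. A. Ladyzhenskaya and V. A. Solonnikov, Unique solvability of an initial- and boundary-value problem for viscous incompressible nonhomogeneous fluids, J. Soviet Math. 9 (1978).
\bibitem{LLT} A. Larios, E. Lunasin and E. S. Titi, Global well-posedness for the 2D Boussinesq system with anisotropic viscosity and without heat diffusion, J. Differential Equations 255 (2013).
\bibitem{LR} Z. Lei and X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.
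\bibitem{MZ1} C. Miao and X. Zheng, On the global well-posedness for the Boussinesq system with horizontal dissipation, arXiv:1203.1372.
\bibitem{MZ2} C. Miao and X. Zheng, Global well-posedness for axisymmetric Boussinesq system with horizontal viscosity, arXiv:1212.4222.
\bibitem{OAI} OpenAI, Finite time blowup for Navier--Stokes, preprint (2026).
\bibitem{Zi} C. Zillinger, On echo chains in the linearized Boussinesq equations around traveling waves, SIAM J. Math. Anal. 55 (2023).
\end{thebibliography}
\end{document}
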